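# Gorenstein duality for higher real K-theories, and exotic invertible spectra at every height divisible by p−1

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be odd and $n=f(p-1)$. We determine the Gross–Hopkins dual of the Lubin–Tate spectrum $E_n$ together with its action of $C_p$. We deduce that the exotic $K(n)$-local Picard group $\kappa_n$ is nonzero, and that it contains an element of order greater than $2p^f/n^2$. At odd primes, the duality and the nonvanishing were previously known only for $f=1$.

## 1. Introduction

Let $E=E_n$ be the Lubin–Tate spectrum of the Honda formal group over $\mathbb F=\mathbb F_{p^n}$. Let $W=W(\mathbb F)$, and let $\mathbb S_n$ be the Morava stabilizer group. The *exotic Picard group* $\kappa_n$ consists of the invertible $K(n)$-local spectra that have the Morava module of the sphere.

The *Gross–Hopkins dual* of $X$ is $I_nX=F(M_nX,I_{\mathbb Q/\mathbb Z})$, where $M_n$ is the monochromatic layer. By [HG, St], the dual of the sphere has the form
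$$I_n\simeq S^{n^2-n}\wedge S\langle\det\rangle\wedge P_n,\qquad P_n\in\kappa_n. \tag{1}$$

### Previous results

- $\kappa_n=0$ when $p$ is large compared with $n$ [HMS].
- For $p=2$, Heard, Li and Shi [HLS] computed $I_n(E^{hC_2})$ at all heights. Using [BGHS], they deduced that $\kappa_n\ne0$.
- For $p$ odd and $n=p-1$, Barthel, Beaudry and Stojanoska [BBS] proved $I_n(E^{hC_p})\simeq\Sigma^{n^2}E^{hC_p}$. Beaudry, Goerss, Hopkins and Stojanoska [BGHS] deduced that $P_{p-1}$ is nontrivial.

The group $\mathbb S_n$ contains $C_p$ exactly when $p-1$ divides $n$. To my knowledge, for $p$ odd and $n=f(p-1)$ with $f\ge2$, neither the dual of $E^{hC_p}$ nor the nonvanishing of $\kappa_n$ was known.

### New results

From now on $p$ is odd, $n=f(p-1)$ with $f\geq 1$, and $C=\langle\gamma\rangle\subset\mathbb S_n$ has order $p$. Equivariant spectra are Borel equivariant. Let $\lambda$ be a nontrivial complex character of $C$.

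**Theorem A.** *Put $k=\frac12n(n-f-1)-1$. There is a $K(n)$-local equivalence of $C$-equivariant $E$-modules*
$$P_n\wedge E\simeq S^{k(\lambda-2)}\wedge E.$$
*If $P_n^{\wedge j}$ is trivial, then $p^f$ divides $jk$. Moreover $p^f\nmid k$. Hence $P_n$ is nontrivial, $\kappa_n\neq0$, and the order of $P_n$ exceeds $2p^f/n^2$.*

Together with [HLS], this shows that **$\kappa_n\ne0$ whenever $p-1$ divides $n$, at every prime.**

**Theorem B.** *Put $m=p^{f+1}-p-n/2$. Then $I_nE\simeq S^{m\lambda}\wedge E$ as $C$-equivariant $E$-modules. If $G\subset\mathbb S_n$ has order $pd$ with $p\nmid d$, then $I_n(E^{hG})\simeq\Sigma^sE^{hG}$ for any $s$ satisfying*
$$(p-1)s\equiv n+2p\pmod{p^{f+1}},\qquad s\equiv2\,\tfrac{p^n-1}{p-1}-n\pmod{2d}.$$

For example, $I_4(E_4^{hC_3})\simeq\Sigma^{32}E_4^{hC_3}$ at $p=3$. Both theorems use the following periodicity theorem. For a virtual real representation $V$ of $C$, put $\chi(V)=\dim V-p\dim V^C$.

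**Theorem C.** *There is an equivalence $S^V\wedge E\simeq E$ of $C$-equivariant $E$-modules if and only if $\dim V$ is even and $p^{f+1}\mid\chi(V)$. In particular, $\pi_aE^{hC}$ contains a unit if and only if $2p^{f+1}\mid a$.*

### Method and credit

The idea comes from Greenlees and Stojanoska [GS]. They obtain self-duality of a ring spectrum from the local cohomology of a Gorenstein coefficient ring. A polynomial ring on generators of degrees $d_1,\dots,d_r$ has shift $a=-\sum d_i-r$, and a linear group action twists its local cohomology by the determinant. They use this to descend the duality when the group order is invertible.

We carry out the descent for a group of order $p$. The ring $E_*$ is a completed localization of a polynomial ring with linear $C$-action, having $p-1$ generators in each degree $2p^j-2$ for $1\le j\le f$. Its shift is $a=-2m$. Theorem B says that $S^{-a}$ must be replaced by a fixed-point-free representation sphere of the same dimension.

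We need the whole Tate spectral sequence of $E$. For $f=1$ it is due to Hopkins and Miller (see [Na]). For general $f$, Hill, Hopkins and Ravenel announced a calculation using power operations [HHR], and the shape of the answer in Sections 4 and 5 is due to them. I know of no published proof, so a complete one is given here. It rests on a faithfully flat descent argument for the space $\mathbb{CP}^\infty_{\mu_p}$ of Hahn, Senger and Wilson [HSW]. The use of the chromatic resolution in Section 6, and the comparison of two dualities in Section 7, follow the strategy of [BBS, BGHS].

## 2. The filtered Tate construction

For a filtered spectrum $\cdots\to X^{t+1}\to X^t\to\cdots$, write $\pi_{a,t}X=\pi_aX^t$. Let $\tau$ be the structure map, $X/\tau$ the associated graded, and
$$\partial:\pi_{a,t}(X/\tau)\to\pi_{a-1,t+1}X$$
the boundary map. The associated spectral sequence has $\mathsf E_2^{a,t}(X)=\pi_{a,t}(X/\tau)$, and $d_r$ has bidegree $(-1,r-1)$. If $\partial x=\tau^{r-2}y$, then $x$ survives to $\mathsf E_r$ and $d_rx=y$. Classes from $\pi_{**}X$ are permanent cycles, and we use the same names for their reductions mod $\tau$. The symbol $\doteq$ means equality up to a unit of $\mathbb Z_{(p)}$.

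For a $C$-spectrum $M$, put $(\mathcal TM)^t=(\tau_{\ge t}M)^{tC}$. This functor is lax symmetric monoidal and has the following standard properties.

- **(T1)** $\mathsf E_2^{a,t}(\mathcal TM)=\hat H^{t-a}(C;\pi_tM)$, and $\lim_t(\mathcal TM)^t=0$. So equivalences between such objects are detected mod $\tau$.
- **(T2)** $\mathcal T$ preserves cofibre sequences that are short exact on homotopy groups.
- **(T3)** $\mathcal T(S^V\wedge M)\simeq\Sigma^{\dim V^C,\dim V}\mathcal TM$, by the inclusion of fixed points.

Put $\mathcal R=\mathcal TE$, a filtered $E_\infty$-ring, and $\mathsf E_r=\mathsf E_r(\mathcal R)$. Let $b\in\mathsf E_2^{2,0}$ be the inverse of the Euler class of $\lambda$.

Write $\operatorname{tr}a=\sum\gamma^ia$ and $Na=\prod\gamma^ia$. An element $z$ with $\operatorname{tr}z=0$ has a class $[z]\in\hat H^{-1}$. As a map to $\hat H^0$, the norm $N$ is additive, multiplicative and $\gamma$-invariant.

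Let $A$ be an $E_\infty$-ring with $C$-action, and let $\rho$ be the real regular representation. The norm of $a\in\pi_{2j}A$ is an equivariant map $S^{2j\rho}\to\tau_{\ge2pj}A$. By (T3) it gives a class
$$\varphi(a)\in\pi_{2j,2pj}\mathcal TA,\qquad\varphi(a)\equiv(-b^{1-p})^jNa\pmod\tau. \tag{2}$$
Here $-b^{1-p}$ is the Euler class of $2\rho-2$.

Let $\mathfrak m=(p,v_1,\dots,v_{n-1})\subset E_*$, and let $J$ be the ideal generated by $p$ and $(\gamma-1)E_*$. The group $C$ acts trivially on $E_*/\mathfrak m$, so $\operatorname{tr}E_*\subset J\subset\mathfrak m$. Hence a homogeneous invariant of $E_*$ is a unit if and only if its class in $\hat H^0$ is a unit.

## 3. A permanent cycle, by descent

Let $I\subset\mathbb Z[C]$ be the augmentation ideal. Consider the pointed $C$-spaces
$$Y=K(\mathbb Z[C],2)=(\mathbb{CP}^\infty)^p,\qquad Z=K(I,2).$$
The space $Z$ is the $\mathbb{CP}^\infty_{\mu_p}$ of [HSW]. The augmentation defines an equivariant line bundle $L$ on $Y$, whose circle bundle is the natural map $\iota:Z\to Y$.

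Multiplication by $1-\gamma^{-1}$ gives a map $\delta:Y\to Z$. Put $\psi=\iota\delta:Y\to Y$. Then $\psi^*L$ is canonically trivial, and $\delta$ is constant on the diagonal $\mathbb{CP}^\infty\subset Y$.

Fix a complex orientation $x$ of $E$, with formal group law $F$. Let $x_0\in E^2Y$ be its pullback along the coordinate of $1\in C$, and put $x_i=\gamma^ix_0$. Set
$$A=E^*Y=E^*[[x_0,\dots,x_{p-1}]],\qquad\nu=x_0\cdots x_{p-1}.$$
The monomials other than the powers of $\nu$ are freely permuted, so
$$\hat H^*(C;A)=\hat H^*(C;E_*)[[\nu]]. \tag{3}$$

Write $\gamma x=g(x)$ in $E^*\mathbb{CP}^\infty$. Modulo $J$, the series $g$ is an automorphism of $F$ with $g^p=1$. Let $\mathrm{ev}:A\to(E_*/J)[[x]]$ be the $C$-invariant ring map sending every $x_i$ to $x$. Then
$$\mathrm{ev}(\psi^*x_i)=\Pi(x):=x-_Fg^{-1}(x).$$
Thus $\Pi$ is the endomorphism $1-g^{-1}$ of $F$ over $E_*/J$.

Modulo $\mathfrak m$, the automorphism $g$ is a primitive $p$th root of unity, so $\Pi^{p-1}$ is a unit times $[p]$. Therefore $\Pi$ modulo $\mathfrak m$ has leading term a unit times $x^{p^f}$.

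**Lemma 3.1.** *Let $\mathcal I$ be either $A$ or the cohomology $\tilde E^*(Y^L)$ of the Thom space. The map*
$$\Psi:\mathcal I^{\oplus p^f}\to A,\qquad(s_i)\mapsto\sum_{0\le i<p^f}\psi^*(s_i)\,\nu^i$$
*induces an isomorphism on Tate cohomology. In the second case, $\psi^*$ uses the trivialization of $\psi^*L$.*

*Proof.* First take $\mathcal I=A$. Let $a_i\in E_*$ lift the coefficients of $\Pi$. The properties of $N$ show that, in (3),
$$\psi^*\nu=N(\psi^*x_0)=\sum_iN(a_i)\nu^i.$$
Rescale $\nu$ to degree zero by an invariant unit. This series then has Weierstrass degree $p^f$ over the complete Noetherian local ring $E_0^C$. By Weierstrass preparation, $E_0^C[[\nu]]$ is free on $1,\dots,\nu^{p^f-1}$ over the power series ring on this series. Tensoring with the finite $E_0^C$-modules $\hat H^s(C;E_t)$ proves the first case.

In either case, filter the source by powers of $\nu$ and the target by powers of $\psi^*\nu$. Both elements are nonzerodivisors, and both filtrations are complete. So $\Psi$ is a Tate isomorphism if and only if
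$$\bar\Psi:(\mathcal I/\nu)^{\oplus p^f}\to A/\psi^*\nu$$
is one.

Now take $\mathcal I=\tilde E^*(Y^L)$. Restriction to the fibre over the base point is a surjection $\mathcal I/\nu\to\tilde E^*(S^2)$. Its kernel has a complete filtration by powers of $(x_0,\dots,x_{p-1})$. The quotients are induced modules, because the nonconstant monomials not divisible by $\nu$ are freely permuted.

Hence the kernel has $H^1=0$, and the standard generator of $\tilde E^2(S^2)$ lifts to an invariant $U\in\mathcal I/\nu$. This $U$ freely generates $\mathcal I/\nu$ over $A/\nu$, and $\psi^*U$ is an invariant unit of $A/\psi^*\nu$. So $\bar\Psi$ is equivariantly isomorphic to the map $\bar\Psi$ of the first case. ∎

Put $\mathcal Y=\mathcal TF(Y_+,E)$ and $y=\varphi(x_0)\in\pi_{-2,-2p}\mathcal Y$. The class $y$ vanishes at the base point.

**Proposition 3.2.** *There is a class $e\in\pi_{-1,-2}\mathcal TF(Z,E)$ whose image in $\hat H^{-1}(C;H^2(Z;E_0))$ is $[x_0]$.*

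*Proof.* Put $\mathcal L=\mathcal TF(Y^L,E)$. By Lemma 3.1, (2) and (T1), the formula $(s_i)\mapsto\sum\psi^*(s_i)y^i$ defines an equivalence from a sum of shifts of $\mathcal Y$ to $\mathcal Y$. It also defines an equivalence from a sum of shifts of $\mathcal L$ to $\mathcal Y$.

The first equivalence shows that $\psi^*$, and hence $\iota^*$, is injective on $\pi_{**}\mathcal Y$. The second lets us write $1=\sum\psi^*(s_i)y^i$ with $s_i\in\pi_{**}\mathcal L$. Restricting this equation to the base point shows that $s_0\in\pi_{-2,-2}\mathcal L$ restricts to the standard generator on the fibre.

The Gysin sequence
$$0\to\tilde E^*Y^L\to\tilde E^*Y\to\tilde E^*Z\to0$$
is exact, so (T2) applies to it. Since $\iota^*$ is injective, $s_0$ maps to zero in $\pi_{**}\mathcal Y$. It is therefore the boundary of a class $e\in\pi_{-1,-2}\mathcal TF(Z,E)$.

In degree $2$, the Gysin sequence maps to the corresponding sequence for $H^2(-;E_0)$, which is
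$$0\to E_0\to E_0\{x_0,\dots,x_{p-1}\}\to H^2(Z;E_0)\to0.$$
The connecting map of this sequence is an isomorphism on Tate cohomology. Up to sign, it sends both $[x_0]$ and the image of $e$ to $1$. Change the sign of $e$ if necessary. ∎

By (3) and (T1), the map $(1,y):\mathcal R\oplus\Sigma^{-2,-2p}\mathcal Y\to\mathcal Y$ is an equivalence. So for each $l$ there is a unique expansion
$$\delta^*e=\sum_{i=1}^lH_iy^i+R_ly^{l+1},\qquad H_i\in\pi_{2i-1,\,2pi-2}\mathcal R,\quad R_l\in\pi_{**}\mathcal Y, \tag{4}$$
and the $H_i$ do not depend on $l$.

## 4. Linear coordinates and the $\mathsf E_2$-page

Represent $e$ mod $\tau$ by $\xi\in\tilde E^2Z$ with $\operatorname{tr}\xi=0$. Let $\zeta_i\in E_{2pi-2}$ be the coefficient of the monomial $\nu^i$ in $\delta^*\xi$. Then $\operatorname{tr}\zeta_i=0$, and
$$\delta^*\xi\equiv\sum_i\zeta_i\nu^i\pmod{(\gamma-1)A},\qquad H_i\equiv\pm b^{(1-p)i}[\zeta_i]\pmod\tau. \tag{5}$$
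Put $q_j=2p^j-2$ and $z_j=\zeta_{p^{j-1}}\in E_{q_j}$.

**Lemma 4.1.** *The element $z_f$ is a unit, and $\mathfrak m=J+(z_1,\dots,z_{f-1})$.*

*Proof.* Lift $\xi$ to $\tilde E^2Y$ and apply $\mathrm{ev}$. By Proposition 3.2, the result is a series $\bar\xi(x)=x+\cdots$. Applying $\mathrm{ev}$ to (5) gives
$$\bar\xi(\Pi(x))=\sum_{i\ge1}\zeta_ix^{pi}\quad\text{over }E_*/J. \tag{6}$$
Reducing mod $\mathfrak m$ shows that $z_1,\dots,z_{f-1}\in\mathfrak m$ and that $z_f$ is a unit.

Now work modulo $J+(z_1,\dots,z_{f-1})$. The leading term of an endomorphism of a formal group law over an $\mathbb F_p$-algebra has degree a power of $p$. So by (6), $\Pi$ has leading term $z_fx^{p^f}$.

We have $(1+g+\dots+g^{p-1})\circ\Pi=0$ in the endomorphism ring. Since $z_f$ is a unit, it follows that $1+g+\dots+g^{p-1}=0$. Therefore $[p]$ is divisible by $\Pi^{p-1}$, and $[p](x)\equiv0\pmod{x^{p^n}}$. So $v_1,\dots,v_{n-1}$ vanish in this quotient. ∎

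Choose a unit $u\in\pi_2E$ and put $w_j=z_j(Nu)^{-p^{j-1}}\in E_{-2}$. These elements have trace zero. Define
$$\mathbb V=\bigoplus_{j=1}^fW[C]w_j/(\operatorname{tr}w_j),\qquad B=\operatorname{Sym}_W(\mathbb V)[(Nw_f)^{-1}].$$
The module $\mathbb V$ has rank $n$. Let $\mathfrak n\subset B$ be the ideal generated by $p$, the $\gamma^aw_j$ for $j<f$, and the $(\gamma^a-1)w_f$.

**Proposition 4.2.** *The equivariant map $B\to E_*$ identifies $E_*$ with the degreewise $\mathfrak n$-adic completion of $B$.*

*Proof.* Clearly $\mathfrak nE_*\subset\mathfrak m$. The ring $E_*/(\mathfrak nE_*+\mathfrak m^2)$ is $\mathbb F[w_f^{\pm1}]\oplus\bar{\mathfrak m}$, where $\bar{\mathfrak m}$ is the image of $\mathfrak m$ and $C$ fixes the first summand. Lemma 4.1 gives $\bar{\mathfrak m}=(\gamma-1)\bar{\mathfrak m}$. Since $(\gamma-1)^p=0$ in characteristic $p$, we get $\bar{\mathfrak m}=0$.

By Nakayama's lemma, $\mathfrak nE_*=\mathfrak m$, so the completed map is surjective. In degree zero, its source is the completed local ring of $\mathbb P^{n-1}_W$ at an $\mathbb F$-point. A surjection between regular local rings of the same dimension is an isomorphism. The other degrees follow on multiplying by powers of $w_f$. ∎

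Put
$$c_j=\varphi(w_j/w_f)\in\pi_{0,0}\mathcal R,\qquad\Delta=\varphi(w_f^{-1})\in\pi_{2,2p}\mathcal R,\qquad h_j=H_{p^{j-1}}\in\pi_{2p^{j-1}-1,\,q_j}\mathcal R,$$
so that $c_f=1$. For $1\le j\le f$, let $\mathcal A_j=\mathbb F[[c_j,\dots,c_{f-1}]][\Delta^{\pm1}]$.

**Proposition 4.3.** *We have*
$$\mathsf E_2=\mathcal A_1[b^{\pm1}]\otimes\Lambda(h_1,\dots,h_f).$$
*All elements of $\mathcal A_1$ are permanent cycles. In $\mathsf E_2$, the class $\varphi(z_j)$ is $c_j$ times a unit of $\mathcal A_1$, and $N(\mathfrak m)\subset(c_1,\dots,c_{f-1})$.*

*Proof.* The polynomial ring over $W$ on $f$ free orbits $\{\gamma^aw_j\}$ has Tate cohomology $\mathbb F[b^{\pm1},Nw_1,\dots,Nw_f]$. Kill the regular sequence $\operatorname{tr}w_1,\dots,\operatorname{tr}w_f$ one element at a time. Each trace acts as zero on Tate cohomology, and the connecting map sends $[w_j]$ to $1$. So each step adjoins an exterior generator $[w_j]$.

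Now invert $Nw_f$ and complete. The ring $B_0$ is finite over $B_0^C$, and $\mathfrak n\cap B_0$ is the only prime above its contraction, because it is $C$-stable. So completion is a flat base change over $B_0^C$ and commutes with Tate cohomology. On Tate cohomology it is completion at $(c_1,\dots,c_{f-1})$, since the $[w_j]$ are nilpotent. Thus
$$\mathsf E_2=\mathcal A_1[b^{\pm1}]\otimes\Lambda([w_1],\dots,[w_f]).$$

The continuous ring map $N:E_0\to\hat H^0(C;E_0)$ kills $J$ and is the Frobenius on $\mathbb F$. By Lemma 4.1, the degree-zero part of $E_*/J$ is topologically generated over $\mathbb F$ by the $w_j/w_f$. So the image of $N$ is exactly $\mathbb F[[c_1,\dots,c_{f-1}]]$, and these classes are permanent cycles by (2).

For $a\in E_{2i}$ we have $\varphi(a)=N(aw_f^i)\Delta^i$ in $\mathsf E_2$. This gives the last two assertions. By (5), it also shows that $h_j$ is $[w_j]$ times a unit of $\mathcal A_1[b^{\pm1}]$. ∎

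## 5. Differentials and periodicity

**Proposition 5.1.** *For every $j\ge1$ we have $\partial(b^{p^{j-1}})\doteq\tau^{q_j-1}H_{p^{j-1}}$.*

*Proof.* We exploit the fact that $\delta$ is constant on the diagonal. Let $X$ be a simply connected pointed $C$-space whose homology is free, even and of finite type. Define
$$G^\epsilon(X)=(\tau_{\ge-2}F(X,\tau_{\ge\epsilon}E))^{tC}\quad(\epsilon=0,1),\qquad\bar G(X)=(\Sigma^{-2}H^2(X;E_0))^{tC}.$$
There is a fibre sequence $G^1(X)\to G^0(X)\to\bar G(X)$, and $G^0(X)=(\mathcal TF(X,E))^{-2}$.

Let $Q=Y/\mathbb{CP}^\infty$ be the quotient by the diagonal. The map $\delta$ factors through a map $Q\to Z$, which is an isomorphism on $H^2$. The diagonal has a nonequivariant retraction, so all three functors take $\mathbb{CP}^\infty\to Y\to Q$ to fibre sequences.

In the resulting $3\times3$ diagram we have $\bar G(Y)=0$. Hence the two composites
$$G^0(Q)\to G^0(Y)\simeq G^1(Y)\to G^1(\mathbb{CP}^\infty),$$
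$$G^0(Q)\to\bar G(Q)\simeq\Sigma^{-1}\bar G(\mathbb{CP}^\infty)\to G^1(\mathbb{CP}^\infty)$$
agree up to sign. We evaluate both on the pullback of $e$, and then map to $F(\mathbb{CP}^l,\mathcal R^1)$. Let $\bar y=\varphi(x)$, regarded as a reduced class in $(\mathcal R^0)^2(\mathbb{CP}^l)$.

*The first composite.* Each term of (4) is formed using a pairing
$$\tau_{\ge2pi-2}F(Y_+,E)\wedge S^{-2i\rho}\to F(Y,E),\qquad i\ge1.$$
The first factor equals $\tau_{\ge2pi-2}F(Y_+,\tau_{\ge1}E)$, and $x_0$ and its norm are defined over $\tau_{\ge0}E$. So the pairing lifts to $\tau_{\ge-2}F(Y,\tau_{\ge1}E)$. This lifts (4) to $G^1(Y)$ term by term. Since $\bar y^{l+1}=0$, the first composite gives $\sum_{i\le l}\tau^{2pi-3}H_i\,\bar y^i$.

*The second composite.* The class $[x_0]$ comes from a generator of $\hat H^{-1}(C;H^2(Q;\mathbb Z))=\mathbb F_p$. It therefore corresponds to a unit multiple of $bx\in\hat H^{-2}(C;H^2(\mathbb{CP}^\infty;\mathbb Z))$. We conclude that
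$$\partial(bx)\doteq\sum_{i=1}^l\tau^{2pi-3}H_i\,\bar y^i\quad\text{in }(\mathcal R^1)^*(\mathbb{CP}^l). \tag{7}$$

On $\mathbb{CP}^1$, the norm of $x$ is the inclusion $S^2\to S^{2\rho}$. So $\bar y$ restricts to the standard generator. Hence every reduced class in the $\mathcal R^1$-cohomology of $\mathbb{CP}^l$ has a unique expansion in $\bar y,\dots,\bar y^l$.

In ordinary cohomology, the norm of $x$ is the Euler class $\prod_{a\in\mathbb F_p}(x+ab^{-1})$ of $\mathcal O(1)\otimes\mathbb C[C]$. So $\bar y=x-b^{p-1}x^p$ over $\mathcal R^0/\mathcal R^1$. This says $b\bar y=bx-(bx)^p$, and hence
$$bx=\sum_{a\ge0}b^{p^a}\bar y^{p^a}.$$
The map $\partial$ is $\mathcal R^0$-linear. Substitute this expansion into (7) and compare coefficients. ∎

Put $b_j=b^{p^{j-1}}$. Rescale $h_j$ so that $\partial b_j=\tau^{q_j-1}h_j$, and put
$$g_j=b_j^{p-1}h_j\in\mathsf E_2^{2p^j-1,\,q_j}.$$
The next result is a form of Kudo's transgression theorem.

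**Proposition 5.2.** *For $1\le j\le f$ there is $\theta_j\in\pi_{2p^j-2,\,pq_j}\mathcal R$ such that*
$$\partial g_j=\tau^{(p-1)q_j-1}\theta_j,\qquad\theta_j\doteq\varphi(z_j)\pmod\tau.$$

*Proof.* Write $i=p^{j-1}$ and $q=q_j$, and work $p$-locally.

*Step 1: a universal formula.* Let $R$ be any filtered $E_\infty$-ring. Suppose that $a\in\pi_{2i,0}(R/\tau)$ and $h\in\pi_{2i-1,q}R$ satisfy $\partial a=\tau^{q-1}h$. These classes are realized by a map $X\to R$, where $X^t=S^{2i-1}$ for $1\le t\le q$ and $X^t=0$ otherwise. We get a map $D_pX\to R$ from the extended power.

The graded pieces of $D_pX$ are $D_{p-l}S^{2i}\wedge D_lS^{2i-1}$, in filtration $lq$ for $0\le l\le p$. They vanish for $2\le l\le p-1$. For $l=1$ the piece is $S^{2pi-1}$, and it maps to $R/\tau$ by $a^{p-1}h$. Its boundary is a map
$$S^{2pi-2}\to(D_pX)^{q+1}\simeq(D_pX)^{pq}=D_pS^{2i-1}.$$
This map defines a power operation $\Theta$, natural in graded $E_\infty$-rings. It also gives a class $\theta\in\pi_{2pi-2,pq}R$ with
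$$\partial(a^{p-1}h)=\tau^{(p-1)q-1}\theta,\qquad\theta\equiv\Theta(h)\pmod\tau.$$
Taking $R=\mathcal R$, $a=b_j$ and $h=h_j$ defines $\theta_j$.

*Step 2: computing $\Theta$.* Let $U=\mathbb Z_{(p)}[v,\gamma v,\dots,\gamma^{p-1}v]$ with $|v|=q$, regarded as a formal $E_\infty$-ring. Put $z=(\gamma-1)v$. Filter $U$ by powers of the ideal generated by the conjugates of $z$, giving $z$ filtration $q$. Then
$$\operatorname{gr}U=\mathbb Z_{(p)}[v]\otimes U',\qquad U'=\operatorname{Sym}(\mathbb Z_{(p)}[C]z/\operatorname{tr}z).$$
Let $R$ be obtained by applying $(-)^{tC}$ in each polynomial degree. As in Proposition 4.3,
$$\mathsf E_2(R)=\mathbb F_p[b^{\pm1},v,Nz]\otimes\Lambda([z]).$$

In polynomial degree $1$, the module $U$ is induced. So Step 1 applies with $a=b^{i-q/2}v$ and $h\doteq b^{(1-p)i}[z]$.

In polynomial degree $p$, the $\mathsf E_2$-page has basis $v^p,\ v^{p-1}[z],\ Nz$ over $\mathbb F_p[b^{\pm1}]$, in filtrations $0,\ q,\ pq$. The abutment has basis $Nv$, which is detected by $v^p$. So $v^{p-1}[z]$ must kill $Nz$, up to a unit. Since $\Theta(h)$ comes from $U'$, it is therefore a nonzero scalar multiple of $\varphi(z)$.

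Finally, send $v$ to $0$, and send $z$ to the unit multiple of $z_j$ for which $h$ maps to $h_j$. This is possible by (5). It gives equivariant maps of graded $E_\infty$-rings
$$\operatorname{gr}U\to U'\to\operatorname{gr}(\tau_{\ge*}E).$$
Indeed, the last two have weight-$t$ part concentrated in homotopy degree $t$, so $E_\infty$-maps between them are just graded ring maps. Naturality of $\Theta$ gives $\Theta(h_j)\doteq\varphi(z_j)$. ∎

Put $r_j=q_j+1$ and $r_j'=(p-1)q_j+1$, so that $r_j<r_j'<r_{j+1}$.

**Theorem 5.3.** *The nonzero differentials are generated by*
$$d_{r_j}b_j=h_j,\qquad d_{r_j'}g_j=\theta_j\qquad(1\le j\le f).$$
*The corresponding pages are*
$$\mathsf E_{r_j}=\mathcal A_j[b_j^{\pm1}]\otimes\Lambda(h_j,\dots,h_f),\qquad
\mathsf E_{r_j'}=\mathcal A_j[b_{j+1}^{\pm1}]\otimes\Lambda(g_j,h_{j+1},\dots,h_f).$$

*Proof.* The elements of $\mathcal A_1$ and the $h_j$ are permanent cycles, and $b$ survives to page $r_1$. So $\mathsf E_{r_1}=\mathsf E_2$.

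Suppose $\mathsf E_{r_j}$ is as stated. The differential $d_{r_j}(b_j^l)=l\,b_j^{l-1}h_j$ has the second displayed algebra as its homology. By Propositions 5.1 and 5.2, all generators of that algebra survive to page $r_j'$, and only $g_j$ supports a differential there.

Its target $\theta_j$ is $c_j$ times a unit of $\mathcal A_j$. For $j=f$ the homology is zero. For $j<f$ it is the algebra claimed for $\mathsf E_{r_{j+1}}$, whose generators all survive to that page. ∎

**Proof of Theorem C.** An equivalence $S^V\wedge E\simeq E$ is the same as a class in $\pi_0(\tau_{\ge0}(S^{-V}\wedge E))^{hC}$ whose underlying element of $E_*$ is a unit. This group surjects onto $\pi_{\dim V^C,\dim V}\mathcal R$, by (T3) and the connectivity of the homotopy orbits.

By the last sentence of Section 2 and (T1), an equivalence therefore exists if and only if $\pi_{\dim V^C,\dim V}\mathcal R$ contains a unit. We determine the bidegrees of the units.

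The class $\Delta$ is a unit of bidegree $(2,2p)$. The class $\theta_f$ is also a unit, and $\tau\partial g_f=0$, so $\tau^{(p-1)q_f}=0$. Since $q_{f+1}-1\ge(p-1)q_f$, Proposition 5.1 gives $\partial(b^{p^f})=0$. So $b^{p^f}$ lifts to a unit of bidegree $(2p^f,0)$.

Conversely, a homogeneous unit of $\pi_{**}\mathcal R$ gives an invertible cycle in
$$\mathsf E_{r_f}=\mathbb F[\Delta^{\pm1},b_f^{\pm1}]\otimes\Lambda(h_f).$$
Such a cycle is a scalar multiple of $\Delta^ib_f^l$ with $p\mid l$.

So the bidegrees of units form the lattice spanned by $(2,2p)$ and $(2p^f,0)$. This lattice consists of the pairs $(a,t)$ of even integers with $t\equiv pa\pmod{p^{f+1}}$. Since $\dim V\equiv\dim V^C\pmod2$, the theorem follows. ∎

## 6. Duality

We use three standard facts; see [St] and [BBS].

**(D1)** Put $Q_0=E$. The chromatic resolution consists of cofibre sequences $Q_i\to L_iQ_i\to Q_{i+1}$ of equivariant $E$-modules, for $0\le i<n$, which are short exact on homotopy. The element $v_i$ acts invertibly on $\pi_*L_iQ_i$, where $v_0=p$. Moreover $Q_n=\Sigma^nM_nE$ and $\pi_*Q_n=H^n_{\mathfrak m}(E_*)$.

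**(D2)** Local duality gives an equivariant isomorphism $\pi_*I_nE\cong\Sigma^nE_*\otimes_{E_0}\Omega^{n-1}_{E_0/W}$, with continuous differentials.

**(D3)** For finite $G\subset\mathbb S_n$ we have $I_n(E^{hG})\simeq(I_nE)^{hG}$, by $K(n)$-local Tate vanishing.

The first step is the determinant calculation of [GS, §6].

**Lemma 6.1.** *The $E_*$-module $\pi_*I_nE$ is free on a homogeneous $C$-invariant generator.*

*Proof.* By Proposition 4.2, $E_0$ is equivariantly a completed local ring of $\mathbb P(\mathbb V)$, and $E_{-2}$ is the corresponding stalk of $\mathcal O(1)$. The Euler sequence gives $\Omega^{n-1}\cong\det\mathbb V\otimes\mathcal O(-n)$. The group $C$ acts trivially on $\det\mathbb V$, because $\mathbb V$ is defined over $\mathbb Z$ and $p$ is odd. Now apply (D2). ∎

It remains to find a twist in which a generator is realized by an equivariant map. For this we take local cohomology of the filtered ring $\mathcal R$. Put
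$$\Gamma_j=\operatorname{fib}(\mathcal R\to\mathcal R[\theta_j^{-1}]),\qquad\Gamma=\Gamma_1\otimes_{\mathcal R}\cdots\otimes_{\mathcal R}\Gamma_{f-1},$$
with $\Gamma=\mathcal R$ when $f=1$.

**Lemma 6.2.** *The spectral sequences of $\mathcal TQ_n$ and $\Sigma^{n,0}\Gamma$ are isomorphic, as modules over that of $\mathcal R$.*

*Proof.* For $i<n$, the element $Nv_i$ acts invertibly on $\mathcal T(L_iQ_i)/\tau$. By Proposition 4.3 it lies in the ideal $(\theta_1,\dots,\theta_{f-1})$ of $\mathsf E_2$. So it acts both invertibly and locally nilpotently on the homotopy of $\Gamma\otimes_{\mathcal R}\mathcal T(L_iQ_i)/\tau$, which must therefore vanish.

By (T2), the boundary maps now give a map $\Gamma\otimes_{\mathcal R}\mathcal TQ_n\to\Sigma^{n,0}\Gamma$ that is an equivalence mod $\tau$.

For $j<f$, the element $Nz_j\in\mathfrak m$ acts locally nilpotently on $\pi_*Q_n$. So the map $\Gamma\otimes_{\mathcal R}\mathcal TQ_n\to\mathcal TQ_n$ is also an equivalence mod $\tau$. ∎

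**Lemma 6.3.** *There is a class $\omega\in\mathsf E_2^{1,\,n-2m}(\Gamma)$ that supports a nonzero differential and is annihilated by every homogeneous nonunit of $\mathsf E_2$.*

*Proof.* The sequence $\theta_1,\dots,\theta_{f-1}$ is regular on $\mathsf E_2$. So, up to a shift,
$$\mathsf E_2(\Gamma)=\mathsf E_2/(\theta_1^\infty,\dots,\theta_{f-1}^\infty).$$
Let $\epsilon_{j,a}\in\pi_{**}\Gamma_j$ be the boundary of $\theta_j^{-a}$. The generator $\prod\theta_j^{-a_j}$ is then the permanent cycle $\prod\epsilon_{j,a_j}$.

Proposition 5.2 gives
$$\partial(g_j\epsilon_{j,1})=\tau^{(p-1)q_j-1}\theta_j\epsilon_{j,1}=0.$$
So $g_j\epsilon_{j,1}$ lifts to a class $\sigma_j\in\pi_{0,-(p-1)q_j}\Gamma_j$.

We claim that, for $1\le j\le f$ and up to a shift,
$$\mathsf E_{r_j}(\Gamma)\cong\mathsf E_{r_j}/(\theta_j^\infty,\dots,\theta_{f-1}^\infty),$$
with generators the permanent cycles $\sigma_1\cdots\sigma_{j-1}\,\epsilon_{j,a_j}\cdots\epsilon_{f-1,a_{f-1}}$. This holds for $j=1$.

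Assume it for some $j<f$. The Leibniz rule determines the differentials from Theorem 5.3. The complex $(\mathsf E_{r_j},d_{r_j})$ is split over $\mathcal A_j$, so
$$\mathsf E_{r_j'}(\Gamma)\cong\mathsf E_{r_j'}/(\theta_j^\infty,\dots,\theta_{f-1}^\infty).$$
On this page the differential sends $g_jc$ to $\theta_jc$, for $c$ not involving $g_j$. Multiplication by $\theta_j$ is surjective on such elements, and its kernel is generated by the fractions with $a_j=1$. So the homology consists of $g_j$ times this kernel. This proves the claim for $j+1$.

Thus $\mathsf E_{r_f}(\Gamma)$ is free over $\mathsf E_{r_f}$ on the permanent cycle $\sigma=\sigma_1\cdots\sigma_{f-1}$. It follows that $\mathsf E_{r_f'}(\Gamma)$ is free over $\mathsf E_{r_f'}$ on $\sigma$. Put $\omega=\theta_f^{-1}g_f\sigma$. Then $d_{r_f'}\omega=\sigma\ne0$.

The bidegree of $\omega$ is
$$\Big(1,\ -(p-1)\sum_{j=1}^fq_j\Big)=(1,\ n-2m).$$
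On the $\mathsf E_2$-page, $\omega$ is a unit times $h_1\cdots h_f/(\theta_1\cdots\theta_{f-1})$. It is killed by $c_1,\dots,c_{f-1},h_1,\dots,h_f$, and these generate the unique maximal homogeneous ideal of $\mathsf E_2$. ∎

**Proof of Theorem B.** Put $M=S^{m\lambda}\wedge M_nE=S^{m\lambda-n}\wedge Q_n$. By (T3) and Lemma 6.2, $\mathcal TM$ has the spectral sequence of $\Sigma^{0,2m-n}\Gamma$. So $\omega$ becomes a class of bidegree $(1,0)$:
$$\omega\in\hat H^{-1}(C;\pi_0M)\subset H_0(C;\pi_0M)=\pi_0(\tau_{\ge0}M)_{hC}.$$

*The image of $\omega$ in $\pi_0M_{hC}$ is nonzero.* Otherwise $\omega$ is the boundary of a class in $\pi_1(\tau_{<0}M)_{hC}$. This group equals $\pi_2(\tau_{<0}M)^{tC}$, since $(\tau_{<0}M)^{hC}$ has no homotopy in nonnegative degrees. The boundary of the corresponding Tate class lies in $\pi_1(\tau_{\ge0}M)^{tC}$. Its reduction mod $\tau$ is $\pm\omega$, because $\hat H^{-1}$ injects into $H_0$. So $\omega$ is a permanent cycle, contradicting Lemma 6.3.

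Choose a homomorphism $\pi_0M_{hC}\to\mathbb Q/\mathbb Z$ that is nonzero on $\omega$. By adjunction it is an equivariant map $S^{m\lambda}\to I_nE$. Let $\ell\in\pi_{2m}I_nE$ be the underlying invariant element.

*The element $\ell$ is a generator.* Write $\ell=a\ell_0$, with $\ell_0$ as in Lemma 6.1. Then $a\in E_*$ is invariant. Let $\tilde\omega\in\pi_0M$ represent $\omega$. If $a$ were not a unit, Lemma 6.3 would give $a\tilde\omega\in(\gamma-1)\pi_*M$. Since $\ell_0$ is invariant, we would get $\ell(\tilde\omega)=\ell_0(a\tilde\omega)=0$, a contradiction.

So the $E$-linear extension $S^{m\lambda}\wedge E\to I_nE$ is an equivalence.

Now let $G$ have order $pd$, with Sylow subgroup $C$, and let $s$ satisfy the two congruences. Then $s$ is even, and
$$\chi(m\lambda-s)=2m+(p-1)s\equiv0\pmod{p^{f+1}}.$$
By Theorem C, there is a class in $\pi_s(I_nE)^{hC}$ whose underlying element $\ell'$ is a generator.

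Under (D2), the form $dv_1\wedge\dots\wedge dv_{n-1}$ generates $\pi_*I_nE/\mathfrak m$. It is $\mathbb S_n$-invariant, because each $v_i$ is invariant modulo its predecessors. Its degree is $2\frac{p^n-1}{p-1}-n$. The group $G$ acts on $\pi_2E/\mathfrak m$ by a character of order dividing $d$. So the second congruence implies that $G$ acts trivially on $\pi_sI_nE/\mathfrak m$.

The transfer of our class from $C$ to $G$ therefore has underlying element congruent to $d\cdot\ell'$ mod $\mathfrak m$, which is a generator. Thus $I_nE\simeq\Sigma^sE$ as $G$-equivariant $E$-modules, and (D3) completes the proof. ∎

## 7. The exotic element

In this section smash products are $K(n)$-local, and $DE=F(E,L_{K(n)}S^0)$. We use two published results.

**(E1)** [BGHS] Let $\mathfrak g$ be the adjoint representation of $\mathbb S_n$. Let $H\subset\mathbb S_n$ be a finite subgroup with elementary abelian Sylow $p$-subgroup. Suppose $\Lambda\subset\mathfrak g$ is an $H$-stable finitely generated free abelian subgroup with $\mathbb Q_p\otimes\Lambda\cong\mathbb Q_p\otimes_{\mathbb Z_p}\mathfrak g$. Then there is an $H$-equivariant equivalence $DE\simeq S^{-\mathbb R\otimes\Lambda}\wedge E$.

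**(E2)** [BBGS] The spectra $E\wedge S\langle\det\rangle$ and $E$ are equivariantly equivalent for any finite subgroup of the kernel of $\det:\mathbb S_n\to\mathbb Z_p^\times$.

Both equivalences may be taken to be $E$-linear. Indeed, all the modules involved are nonequivariantly free of rank one. In such a module, the generators are exactly the homogeneous classes with nonzero $K(n)$-Hurewicz image. So any equivariant equivalence sends the unit class to a generator, and we may extend that class $E$-linearly.

**Proof of Theorem A.** Statement (E2) applies to $C$, because $\mathbb Z_p^\times$ has no $p$-torsion. Statement (E1) applies because every $\mathbb Q_p$-representation of $C$ is defined over $\mathbb Q$. Write $V_{\mathrm{ad}}=\mathbb R\otimes\Lambda$.

The representation $\mathbb Q_p\otimes_{\mathbb Z_p}\mathfrak g$ is a central division algebra of dimension $n^2$, with $C$ acting by conjugation. The fixed subspace is the centralizer of the field $\mathbb Q_p(\gamma)$, and it has dimension $n^2/(p-1)=nf$. So $\chi(V_{\mathrm{ad}})=n^2-pnf$.

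Since $I_n$ is invertible, $I_nE\simeq DE\wedge I_n$. Combining this with (1), (E1), (E2) and Theorem B gives
$$P_n\wedge E\simeq S^V\wedge E,\qquad V=m\lambda+V_{\mathrm{ad}}-(n^2-n).$$
The dimension of $V$ is even, and modulo $p^{f+1}$ we have
$$\chi(V)\equiv(-2p-n)+(n^2-pnf)+(p-1)(n^2-n)=p(n^2-nf-n-2)=2pk.$$
Since $\chi(\lambda-2)=2p$, Theorem C gives $P_n\wedge E\simeq S^{k(\lambda-2)}\wedge E$.

If $P_n^{\wedge j}$ is trivial, then $S^{jk(\lambda-2)}\wedge E\simeq E$. By Theorem C again, $p^f\mid jk$.

It remains to show that $p^f\nmid k$. Since $n\equiv-f\pmod p$, we have
$$2k\equiv2f^2+f-2\pmod p.$$
For $f=1$ and $f=2$ the right side is $1$ and $8$. For $p=3$ it is nonzero for every $f$. In all these cases $p\nmid k$.

In the remaining cases $p\ge5$ and $f\ge3$. Then $f^2/2<5^{f-2}$, so
$$0<k<\tfrac12f^2p^2<p^f.$$

Thus $P_n$ is always nontrivial. Finally, $0<|k|<n^2/2$, so the order of $P_n$ is at least $p^f/\gcd(p^f,k)>2p^f/n^2$. ∎

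**Remarks.**

1. The polynomial $2f^2+f-2$ has discriminant $17$. If $17$ is not a square mod $p$, as for $p=3,5,7,11$, then $P_n$ has order at least $p^f$ for every $f$.
2. For $f=1$, Theorem B gives the shifts $n^2$ for $C_p$ and $np^2+n^2$ for $C_p\rtimes C_{n^2}$, in agreement with [BBS]. Theorems A and C give $P_n\wedge E\simeq\Sigma^{p^2+p}E$ equivariantly, in agreement with [BGHS].
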